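\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\ev}{ev}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}\newcommand{\lat}{\mathscr L}\newcommand{\m}{\mathfrak m}
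\newcommand{\Lalg}{L_{\mathrm{alg}}}\newcommand{\TNM}{\T^{\mathrm{NM}}}
\newcommand{\rbar}{\overline{\rho}_f}

\begin{document}

\title[The congruence ideal of a Saito-Kurokawa lift]{The congruence ideal of a Saito-Kurokawa lift and the Bloch-Kato conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a newform of level 1 and weight $2k-2$ with $k$ even, and let $p>2k-2$ be a prime. We prove that three numbers agree: the valuation of $\Lalg(k,f)$, the length of the Selmer group of $\rho_f\otimes\varepsilon^{1-k}$, and the depth of the congruence between the Saito-Kurokawa lift of $f$ and non-Maass cusp forms. If $\rbar$ is irreducible there is no further hypothesis. If $\rbar$ is reducible we need only that $p$ fail to divide one member of an explicit infinite list of Bernoulli numbers. The proof compares the Saito-Kurokawa lift with a theta lift to the orthogonal group of the lattice $E_7$.
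\end{abstract}

\maketitle

\section{Introduction}

The Bloch-Kato conjecture \cite{BK} predicts that a critical value of the $L$-function of a newform, divided by a suitable period, gives the order of a Selmer group. Let $f$ be a newform of level 1 and weight $2k-2$ with $k$ even, let $p>2k-2$, and let $v$ be the valuation of a $p$-adic coefficient field. At the point $s=k$ a third quantity is in play. The congruences between the Saito-Kurokawa lift $F_f$ and cusp forms orthogonal to the Maass space are measured by the quotient $\TNM/I_f$ of the non-Maass Hecke algebra by the CAP ideal. Let $W_k$ be the divisible Galois module attached to $\rho_f\otimes\varepsilon^{1-k}$. Assuming that $f$ is ordinary and $\rbar$ is irreducible, Brown \cite{Br07,Br11} proved that
\begin{multline*}
\length\Sel(W_k)\ \ge\ \length \TNM/I_f\ \ge\ v(\Lalg(k,f))\\
-v\big(L(3-k,\chi)\,\Lalg(k-1,f,\chi_D)\,\Lalg(1,f,\chi)\,\Lalg(2,f,\chi)\big),
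\end{multline*}
where $\chi$ is an auxiliary Dirichlet character and $D$ an auxiliary discriminant. This is the expected lower bound only if $\chi$ and $D$ can be chosen to make four $L$-values units. We remove the auxiliary values and the ordinarity, allow reducible $\rbar$, and replace both inequalities by equalities.

\begin{theorem}\label{main}
Let $k$ be even, $p>2k-2$ a prime, and $f$ a newform of weight $2k-2$ and level 1. Then
\[
\length \TNM/I_f\ \le\ \length\Sel(W_k)\ \le\ v(\Lalg(k,f)).
\]
Both inequalities are equalities in each of the following cases:
\begin{enumerate}
\item $\rbar$ is irreducible;
\item $\rbar$ is reducible and $p\nmid B_kB_{k-2}$;
\item $\rbar$ is reducible and $p\nmid D\,L(2-k,\chi_D)$ for some fundamental discriminant $D<0$.
\end{enumerate}
\end{theorem}

In particular, in these cases $F_f$ is congruent to a non-Maass eigenform exactly when $\Lalg(k,f)$ is not a unit. This criterion goes back to Harder \cite{Har} and was conjectured by Katsurada \cite{Kts}. One implication was known under auxiliary hypotheses like those above \cite{Br07,Kts,AB}. Lower bounds for Selmer groups also come from Iwasawa main conjectures. Those of \cite{SU14,FW} need a prime dividing the level and those of \cite{BCS,Xu} need ordinarity; see also \cite{CLW}. They give no information about $\TNM/I_f$.

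The method is the one introduced by Ribet \cite{Rib}, and we start from Brown's pullback of a Siegel Eisenstein series. The character $\chi$ is disposed of by a nonvanishing theorem for twists of $3$-power conductor. The discriminant $D$ is the real difficulty. It enters only through the period of the Jacobi form $\phi$ attached to $f$. If $\delta$ is the valuation of the ratio of that period to a canonical period of $f$, then what the pullback gives is
\[
\length\TNM/I_f\ \ge\ v(\Lalg(k,f))+\delta .
\]
For irreducible $\rbar$ we do not look for a good $D$. Instead we lift the same form $\phi$ to the compact group $\SO(E_7)$. We show that the theta series of $E_7$ span the Jacobi cusp forms integrally. This produces a second congruence, in which $\delta$ appears with the opposite sign:
\[
\length\Sel(W_{k+1})\ \ge\ v(\Lalg(k+1,f))-\delta .
\]
Kato's upper bounds for the two Selmer groups then force $\delta=0$. For reducible $\rbar$ we bound $\delta$ by a congruence with an Eisenstein series.

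We do not prove the equalities at a prime that divides $B_{2k-2}$, $B_kB_{k-2}$ and all the numbers $D\,L(2-k,\chi_D)$. We know of no such prime, but we cannot exclude one. Two of our inputs should also be pointed out. Case (1) uses Arthur's classification for $\SO(E_7)$ \cite{Art,Tai}. When $\rbar$ is irreducible but the image of $\rho_f$ contains no conjugate of $\SL_2(\Z_p)$, the upper bound for the Selmer groups uses the recent preprint \cite{Xu}.

\section{Notation}

Throughout, $k$ is even, $w=2k-2$, $p>w$ is prime, and $f$ is a newform of weight $w$ and level 1. Thus $k\ge10$ and $p\ge19$. Fix an isomorphism $\C\cong\overline{\Q}_p$. Let $E$ be a finite extension of $\Q_p$ containing the cube roots of unity, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$. We enlarge $E$ when needed, which multiplies all terms of Theorem \ref{main} by the same factor. Lengths are taken over $\OO$, and $v$ is the valuation with $v(\varpi)=1$. We write $x\sim y$ if $v(x)=v(y)$.

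Let $\varepsilon$ be the cyclotomic character, of Hodge-Tate weight $1$, and $\omega$ its reduction. The representation $\rho_f$ has determinant $\varepsilon^{w-1}$. If $\rbar$ is reducible, then its semisimplification is $1\oplus\omega^{w-1}$ and $p\mid B_w$, so that $w<p-1$ \cite{SD}. We write $M_n(\OO)$ and $S_n(\OO)$ for the modular forms and cusp forms of level 1 with coefficients in $\OO$. Put $e(z)=e^{2\pi iz}$, $q=e(\tau)$ and $u(y)=\left(\begin{smallmatrix}1&y\\0&1\end{smallmatrix}\right)$.

For an $\OO$-algebra $A$, let $\V_A$ be the dual of the module of polynomials $P(z)$ over $A$ of degree at most $w-2$. A \emph{symbol} is a homomorphism from the divisors of degree 0 on $\mathbb P^1(\Q)$ to $\V_A$. The group $\GL_2(\Z_{(p)})$ acts on symbols on the right in the usual way, so that
\[
(\Psi|u(y))\{r,s\}(P)=\Psi\{r+y,s+y\}(P(z-y)).
\]
A superscript $\pm$ denotes an eigenspace of $\diag(-1,1)$. A symbol fixed by $\SL_2(\Z)$ defines a cocycle $\gamma\mapsto\Psi\{\infty,\gamma\infty\}$. Its class vanishes exactly when $\Psi$ is a multiple of the boundary symbol $\{r,s\}\mapsto\ev_s-\ev_r$, where $\ev_{a/c}(P)=c^{w-2}P(a/c)$. The boundary symbol has sign $+$.

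The module $H=H^1(\SL_2(\Z),\V_\OO)$ is torsion free. Let $\Phi_f\{r,s\}(P)=\int_r^sf(z)P(z)\,dz$. The canonical periods $\Omega^\pm$ are defined, up to units, by requiring the class of $\Phi_f^\pm/\Omega^\pm$ to be a primitive element of $H$. For a primitive character $\chi$ of conductor $N$ prime to $p$, and $1\le j\le w-1$, put
\[
\Lalg(j,f,\chi)=\frac{L(j,f,\chi)}{\tau(\chi)(2\pi i)^j\Omega^\pm},\qquad \pm=(-1)^{j-1}\chi(-1).
\]
Since $p>w$, the image of $u(1)-1$ on $\V_\OO$ is saturated. So the class of $\Phi_f^\pm/\Omega^\pm$ is represented by an integral cocycle vanishing on $u(1)$. In other words, adding a multiple of the boundary symbol to $\Phi^\pm_f/\Omega^\pm$ gives an integral symbol $\Phi^\pm$ of sign $\pm$, and the reduction of $\Phi^\pm$ has nonzero class. If $N>1$ or $1<j<w-1$, the boundary symbol does not contribute to Birch's formula, which reads
\begin{equation}\label{birch}
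\Lalg(j,f,\chi)\sim\sum_{a\bmod N}\overline\chi(a)\,\Phi^\pm\{\infty,a/N\}\big((z-a/N)^{j-1}\big).
\end{equation}

Let $\T^S$ be the $\OO$-algebra generated by the Hecke operators on $\mathcal S_k(\Sp_4(\Z))$, and let $\TNM$ be its image on the orthogonal complement of the Maass space. Let $\lambda_F:\T^S\to\OO$ be the eigenvalue character of $F=F_f$. The CAP ideal $I_f$ is the image of $\ker\lambda_F$ in $\TNM$. Thus
\begin{equation}\label{cap}
\length\TNM/I_f=\min\{v(\lambda_F(t)) : t\in\T^S\text{ kills all non-Maass forms}\}.
\end{equation}

\section{Twisted $L$-values modulo $p$}

The aim of this section is to find a character $\chi$ for which the values $L(3-k,\chi)$ and $\Lalg(j,f,\chi)$ are simultaneously units. In weight two, He and Yan \cite{HY} proved such nonvanishing for all large conductors $3^n$. We work in higher weight, but need only some $n$. The passage from characters to symbols by a trace is Washington's \cite{Was}, and the idea of Lemma \ref{sieve} comes from Vsemirnov \cite{Vse}.

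All symbols in this section take values in $\V_\F$. Suppose $\Psi$ is fixed by a group $\Gamma\subset\SL_2(\Z_{(p)})$ of matrices congruent to $1$ modulo $p$. Then $\gamma\mapsto\Psi\{x,\gamma x\}$ is a homomorphism $h_\Psi:\Gamma\to\V_\F$. It is independent of $x$, and so kills unipotent elements. Call $\Psi$ \emph{negligible} if it is fixed by a congruence subgroup on which $h_\Psi$ vanishes. Negligible symbols form a subspace stable under $\GL_2(\Z_{(p)})$. We will use Wohlfahrt's theorem that a congruence subgroup containing all conjugates of $u(N)$ contains $\Gamma(N)$.

Define $m\ge1$ by $3^m\,\|\,\#\F^\times$. Let $\Phi$ be the reduction of $\Phi^+$ or of $\Phi^-$. For a primitive $3^m$-th root of unity $\zeta\in\F$ put
\[
\Phi_\zeta=\sum_{b\bmod 3^m}\zeta^b\,\Phi|u(b/3^m).
\]
This symbol is fixed by $\Gamma(3^{2m})$.

\begin{lemma}\label{ihara}
If $P\neq0$, then $\gamma\mapsto h_{\Phi_\zeta}(\gamma)(P)$ does not vanish on any congruence subgroup.
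\end{lemma}

\begin{proof}
The polynomials for which it does vanish on some congruence subgroup form a subspace stable under $\Gamma(3^{2m})$. This group surjects onto $\SL_2(\F_p)$, which acts irreducibly. So if the lemma fails, $\Phi_\zeta$ is negligible.

An element of $\GL_2(\Z)$ congruent to $\diag(d,\pm d^{-1})$ modulo $3^{2m}$ carries $\Phi_\zeta$ to a nonzero multiple of $\Phi_{\zeta'}$, where $\zeta'=\zeta^{\pm d^2}$. These exponents exhaust $(\Z/3^m)^\times$, so every $\Phi_{\zeta'}$ is negligible. Summing over $\zeta'$ shows that $2\Phi-\Phi|u(1/3)-\Phi|u(2/3)$ is negligible. Hence, modulo negligible symbols, $\Phi$ is fixed by $u(1/3)$ and by $\SL_2(\Z)$. These generate $\SL_2(\Z[1/3])$.

We now use Ihara's argument. Let $\Gamma_1=\Gamma(p)$, let $\Gamma_2$ be its conjugate by $\diag(3,1)$, and let $\Gamma_{12}=\Gamma_1\cap\Gamma_2$. Let $\Phi'$ be the average of $\Phi|\gamma$ over the four cosets $\Gamma_{12}\backslash\Gamma_2$. Then $\Phi'-\Phi$ is negligible and fixed by $\Gamma_{12}$. By Wohlfahrt's theorem $h_{\Phi'-\Phi}$ vanishes on $\Gamma(3p)$. As $[\Gamma_{12}:\Gamma(3p)]=6$, it vanishes on $\Gamma_{12}$. So $h_\Phi$ and $h_{\Phi'}$ glue to a homomorphism on
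\[
\Gamma_1*_{\Gamma_{12}}\Gamma_2=\ker\big(\SL_2(\Z[1/3])\to\SL_2(\F_p)\big).
\]
By the congruence subgroup property \cite{Ser}, $\Phi$ is negligible. Wohlfahrt's theorem now shows that the cocycle of $\Phi$ factors through $\SL_2(\F_p)$. It vanishes on the Sylow subgroup generated by $u(1)$, so it is a coboundary. This is a contradiction.
\end{proof}

\begin{lemma}\label{sieve}
Let $M=3^{2m}p$ and $P\ne0$, and for coprime integers $a,c$ put $\varphi(a,c)=\Phi_\zeta\{\infty,a/c\}(P)$. Every infinite arithmetic progression of positive integers contains an infinite progression of $n$ such that $\varphi(a,3^n)\ne0$ for some $a\equiv1\pmod M$.
\end{lemma}

\begin{proof}
Since $h_{\Phi_\zeta}$ kills unipotent elements,
\begin{equation}\label{moves}
\varphi(a,c)=\varphi(a+Mc,c)=\varphi(a,c+Ma).
\end{equation}
We may assume that the progression is $\{r+hi:i\ge0\}$ with $r\ge2m$ and $p-1\mid h$. Then $3^{r+hi}\equiv3^r\pmod M$. By \eqref{moves}, for fixed $a\equiv 1\pmod M$ the value $\varphi(a,3^{r+hi})$ is periodic in $i$. So it is enough to find one nonzero value. Suppose there is none.

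Choose distinct primes $g_1,\dots,g_4\equiv-1\pmod{3^rM}$. Let $Q$ be their product and $\mathcal A$ the monoid generated by the $-g_i$. The closure of the powers of $3^h$ in $\prod\Z_{g_i}^\times$ is an open subgroup, so it contains all elements congruent to $1$ modulo some power $Q^{e}$. Put $M'=16\cdot3^rMQ^e$. If $a'\in\mathcal A$ and $c'\equiv3^r\pmod{M'}$, then $c'\equiv3^{r+hi}\pmod{Ma'}$ for some $i\ge 0$. Hence $\varphi(a',c')=0$.

Now let $(a,c)\equiv(1,3^r)\pmod{M'}$ be any coprime pair. By \eqref{moves} and Dirichlet's theorem we may assume that $a$ is a prime not dividing $c+3^r$. Put $c_0=-c/3^r$ and $U=aM'/3^r$. Then $16\mid U$, and both $c_0$ and $(c_0-1)/2$ are prime to $U$. By \cite[Lemma 1]{HB} there are $\gg x/\log^2x$ primes $\ell\le x$ with $\ell\equiv c_0\pmod U$ such that every prime factor of $(\ell-1)/2$ is at least $((\ell-1)/2)^{1/4}$.

Such an $\ell$ is congruent to $-1$ modulo $4g_1$, so $-g_1$ is not a square modulo $\ell$. The image of $\mathcal A$ in $\F_\ell^\times$ therefore has odd index. It is either all of $\F_\ell^\times$ or of order at most $2x^{3/4}$. For four multiplicatively independent integers, the number of primes modulo which they generate a group of order at most $y$ is $O(y^{5/4})$; see \cite[Lemma 2]{GM}. This excludes only $O(x^{15/16})$ primes. So for some large $\ell$ there is $a'\in\mathcal A$ with $a'\equiv a\pmod\ell$.

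Put $c'=-3^r\ell$. Then $c'\equiv c\pmod{M'a}$ and $a'\equiv a\pmod{Mc'}$, and therefore
\[
\varphi(a,c)=\varphi(a,c')=\varphi(a',c')=0 .
\]
Thus $\varphi$ vanishes on an orbit of $\Gamma(M')$, contradicting Lemma \ref{ihara}.
\end{proof}

\begin{theorem}\label{twists}
For infinitely many $n$, every even primitive character $\chi$ of conductor $3^n$ has the property that $L(3-k,\chi)$ and all $\Lalg(j,f,\chi)$, $1\le j\le w-1$, are units.
\end{theorem}

\begin{proof}
Let $n\ge2m$, let $\psi:\Z[1/3]/\Z\to\F$ be an even function, and suppose that $\sum_a\chi(a)\psi(a/3^n)=0$ in $\overline\F$. By parity we may restrict the sum to $a\equiv1\pmod 3$, where $\chi$ is faithful of $3$-power order. A root of unity of $3$-power order not lying in $\F$ has trace $0$ to $\F$. Multiply by $\overline\chi(a)$ for a fixed $a\equiv1\pmod{3^m}$ and take the trace to $\F$. With $\zeta=\chi(1+3^{n-m})$, this gives
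\begin{equation}\label{trace}
\sum_{b=0}^{3^m-1}\zeta^b\,\psi(a/3^n+b/3^m)=0\qquad\text{for all }a\equiv1\pmod{3^m}.
\end{equation}

First take $\psi(x)=\Phi\{\infty,x\}((z-x)^{j-1})$, with $\Phi$ of sign $(-1)^{j-1}$. If $p-1\mid n$ and $a\equiv1\pmod M$, the left side of \eqref{trace} is $\Phi_\zeta\{\infty,a/3^n\}((z-1)^{j-1})$. Start from the multiples of $p-1$ and apply Lemma \ref{sieve} successively to the finitely many pairs $(j,\zeta)$. We obtain a progression of $n$ on which \eqref{trace} fails for all of them. By \eqref{birch} the values $\Lalg(j,f,\chi)$ are then units.

For $L(3-k,\chi)$ take the periodic Bernoulli function $\psi(x)=B_{k-2}(\{x\})$. If $0<a<3^{n-m}$, the left side of \eqref{trace} is a polynomial in $a/3^n$ of degree $k-3<p$, with leading coefficient $(k-2)/(\zeta-1)$. For large $n$ these numbers $a/3^n$ cover $\F_p$, so \eqref{trace} fails.
\end{proof}

\section{Congruences between Saito-Kurokawa lifts and non-Maass forms}

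We now bound $\TNM/I_f$ from below in terms of the period of a Jacobi form.

\subsection{The Saito-Kurokawa correspondence}
Let $J$ be the module of Jacobi cusp forms
\[
h=\sum_{n,r}c_h(4n-r^2)\,q^ne(rz)
\]
of weight $k$ and index 1 with coefficients in $\OO$. We recall some facts from \cite{EZ}. As a Hecke module, $J\otimes\C$ is isomorphic to $S_w(\C)$. The Maass lift $h\mapsto F_h$ is a Hecke equivariant isomorphism onto the Maass space, and $F_h$ has integral coefficients exactly when $h$ does. Let $\phi$ be a primitive element of $J$ with real coefficients corresponding to $f$, so that $F=F_\phi$. For a fundamental discriminant $-n<0$,
\begin{equation}\label{shimura}
\sum_{t\ge1}c_\phi(nt^2)t^{-s}=c_\phi(n)\,\frac{L(s,f)}{L(s-k+2,\chi_{-n})}.
\end{equation}
The formulas of Kohnen-Skoruppa \cite{KS} and Kohnen-Zagier \cite{KZ} give
\begin{align}
\langle F,F\rangle&\sim\pi^{-k}L(k,f)\,\langle\phi,\phi\rangle,\label{ks}\\
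c_\phi(|D|)^2\langle f,f\rangle&\sim\pi^{1-k}L(k-1,f,\chi_D)\,\langle\phi,\phi\rangle\qquad(D<0,\ p\nmid D).\label{kz}
\end{align}
The map $h\mapsto\langle h,\phi\rangle/\langle\phi,\phi\rangle$ is the projection onto $\phi$, so it is defined over $E$. We can therefore define $\Omega_\phi$ and $\delta$ by
\[
\langle J,\phi\rangle=\Omega_\phi\OO,\qquad\delta=v(\Omega_\phi/\Omega^+).
\]

\subsection{Pullbacks of Siegel Eisenstein series}
The next result is contained in \cite[\S3 and \S5]{Br11}, and rests on Shimura's pullback formula. That part of \cite{Br11} makes no assumption on $\rbar$ or on ordinarity.

\begin{theorem}[Brown]\label{pullback}
Let $\chi$ be an even primitive character of conductor $N>1$, with $p\nmid N[\Sp_4(\Z):\Gamma_0(N)]$. There is a function $\mathcal E(Z,W)$ with $p$-integral Fourier coefficients, which is a cusp form of weight $k$ and level 1 in each variable, such that
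\[
\langle\mathcal E(Z,\cdot),F\rangle=A\,\pi^{-3}L(3-k,\chi)L(1,f,\chi)L(2,f,\chi)\,F(Z)
\]
with $A$ a unit.
\end{theorem}

\begin{proposition}\label{siegel}
We have $\length\TNM/I_f\ge v(\Lalg(k,f))+\delta$.
\end{proposition}

\begin{proof}
Take $\chi$ as in Theorem \ref{twists}; the index of $\Gamma_0(3^n)$ is $40\cdot3^{3n-3}$. Let $G(W)$ be the Fourier coefficient of $\mathcal E$ in $Z$ at an index where $F$ has a unit coefficient. Then $G$ is an integral cusp form and $\langle G,F\rangle\sim\Omega^+\Omega^-$. Suppose $t\in\T^S$ kills the non-Maass forms. Then $tG=F_h$ for some $h\in J$, and by \eqref{ks}
\[
\lambda_F(t)\,\Omega^+\Omega^-\sim\langle F_h,F\rangle=\frac{\langle h,\phi\rangle}{\langle\phi,\phi\rangle}\langle F,F\rangle\sim\langle h,\phi\rangle\,\Omega^-\Lalg(k,f).
\]
As $\langle h,\phi\rangle\in\Omega_\phi\OO$, the result follows from \eqref{cap}.
\end{proof}

\subsection{Eisenstein primes}
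We use the integral comparison theorem (\cite{FJ}, \cite[\S1]{DFG}). Identified with \'etale cohomology, $H$ is Fontaine-Laffaille at $p$. Its filtered module has jumps $0$ and $w-1$, and $\Fil^{w-1}=M_w(\OO)$, compatibly with the $T(\ell)$ for $\ell\ne p$. Let $\m$ be the maximal ideal of $f$ in the algebra that these operators generate. Part (a) below is a form of a theorem of Ohta \cite{Oht}, and the congruence used for the other parts is in the style of \cite{Vat}.

\begin{proposition}\label{eis}
Suppose that $\rbar$ is reducible.
\begin{enumerate}
\item[(a)] The Hecke modules $H^-_\m$ and $M_w(\OO)_\m$ are isomorphic.
\item[(b)] If $p\nmid B_kB_{k-2}$, then $\Lalg(k,f)$ is a unit.
\item[(c)] If $p\nmid D\,L(2-k,\chi_D)$ for a fundamental discriminant $D<0$, then $\delta\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The simple subquotients of the Galois module $H_\m$ are $1$ and $\omega^{1-w}$. Consider Fontaine-Laffaille modules with these constituents, and the two functors ``minus part'' and ``$\Fil^{w-1}$''. Both are exact, kill the first character, and have rank one on the second. So both are pro-represented by the projective cover of $\omega^{1-w}$, and they are isomorphic. This proves (a).

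As $w<p-1$, a form of weight $w$ modulo $\varpi$ is determined by its coefficients of index prime to $p$. Hence $(H^-/\varpi)[\m]$ has dimension one, and the cuspidal Hecke algebra is dual to $S_w(\OO)$.

Let $G_w=-B_w/2w+\sum\sigma_{w-1}(n)q^n$. Its regularized periods define a cocycle; see \cite{Hab,Zag}. The minus part of this cocycle is $p$-integral, since its values on the standard generators are integral combinations of $B_w$ and the products $B_jB_{w-j}$. Its value on $u(1)$ is divisible by $B_w$, so modulo $p$ it comes from a symbol $\Phi_G$. The regularization terms are also divisible by $B_w$. So for $1<j<w-1$ and $\chi(-1)=(-1)^j$, the sum in \eqref{birch} for $\Phi_G$ is congruent to a unit times
\[
L(1-j,\overline\chi)\,L(j+1-w,\chi).
\]
For $(j,\chi)=(k,1)$ this is a unit times $B_kB_{k-2}$. For $(j,\chi)=(k-1,\chi_D)$ it is $L(2-k,\chi_D)^2$. Under either hypothesis $\Phi_G$ is therefore nonzero, and by multiplicity one it is a unit times the reduction of $\Phi^-$. This proves (b), and shows in case (c) that $\Lalg(k-1,f,\chi_D)$ is a unit.

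Let $\eta_f=\langle f,f\rangle/\Omega^+\Omega^-$. Up to a unit this is the cup product of the classes of $\Phi^+$ and $\Phi^-$, and the cup product is perfect on the parabolic part of $H$ \cite{Hid}. So the projection of the parabolic part of $H^-$ to the line of $f$ is generated by $\eta_f^{-1}\Phi^-$. By (a), the projection of $S_w(\OO)$ to $Ef$ is $\eta_f^{-1}\OO f$. By duality, $\eta_f$ times the projector onto $f$ is an integral Hecke operator. Applying it to $J$ gives $\eta_f\Omega_\phi/\langle\phi,\phi\rangle\in\OO$. Now \eqref{kz} yields
\[
\delta\ \ge\ v\Big(\frac{\langle\phi,\phi\rangle}{\eta_f\Omega^+}\Big)=v\Big(\frac{c_\phi(|D|)^2}{\Lalg(k-1,f,\chi_D)}\Big)\ \ge\ 0 .\qedhere
\]
\end{proof}

\section{Theta series of the lattice $E_7$}

In this section we construct the second congruence. Algebraic modular forms for $E_7$ were studied in \cite{CR}, and congruences among them were found numerically in \cite{BDM}.

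\subsection{Basic definitions and results}
Write $E_8=D_8\cup(D_8+(\frac12,\dots,\frac12))$. Let $\alpha=(1,-1,0,\dots,0)$, and let $L=E_8\cap\alpha^\perp$, a lattice of type $E_7$. Put $\nu=k-4$. Let $\mathcal H$ be the module of harmonic polynomials of degree $\nu$ on $L\otimes\OO$, extended to $E_8$ by orthogonal projection. Define $\Theta:\mathcal H\to J$ by
\[
\Theta(P)=\sum_{x\in E_8}P(x)\,q^{(x,x)/2}e((x,\alpha)z).
\]
Its coefficients are
\[
c_{\Theta(P)}(n)=\sum_{x\in L^*,\ 2(x,x)=n}P(x).
\]
Let $\mathcal M\subset\mathcal H$ be the invariants of $\mathrm O(L)$. The order of this group is prime to $p$, so $\Theta(\mathcal M)=\Theta(\mathcal H)$.

Since $p>2\nu+3$, the harmonic projection is defined over $\OO$. Hence the symmetric pairing $[P,P']=P(\partial)P'/\nu!$ is perfect on $\mathcal H$ and on $\mathcal M$. Let $Z_x\in\mathcal H$ be the harmonic projection of $y\mapsto(x,y)^\nu$. Then $[Z_x,P]=P(x)$, and
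\begin{equation}\label{zonal}
Z_x(x)=\frac{5\cdot6\cdots(\nu+4)}{5\cdot7\cdots(2\nu+3)}\,(x,x)^\nu\sim(x,x)^\nu .
\end{equation}

The genus of $L$ has one class, so $\mathcal M$ is a space of algebraic modular forms of level 1 for $\SO(L)$. For $\ell\nmid2p$ put $T_\ell P=\ell^\nu\sum_{L'}P\circ\gamma_{L'}$. Here $L'$ runs over the $\ell$-neighbors of $L$, and $\gamma_{L'}:L\to L'$ is an isometry. These operators preserve $\mathcal M$ and are self-adjoint. They satisfy Eichler's commutation relation
\begin{equation}\label{eichler}
\Theta\circ T_\ell=\big(T(\ell)+\ell^{k-3}+\ell^{k-2}+\ell^{k-1}+\ell^k\big)\circ\Theta .
\end{equation}
To check it, work at $\ell$ and count the neighbors containing a vector $x$ with $2(x,x)=n$ integral. There is one if $x\in\ell^{-1}L\setminus L$. There are $1+\ell+\dots+\ell^4+(\frac{-n}{\ell})\ell^2$ if $x\in L\setminus\ell L$, and $1+\ell+\dots+\ell^5$ if $x\in\ell L$. Now compare with the formula
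\[
c_{T(\ell)h}(n)=c_h(\ell^2n)+\Big(\frac{-n}{\ell}\Big)\ell^{k-2}c_h(n)+\ell^{2k-3}c_h(n/\ell^2).
\]

\subsection{An integral basis problem}
For $x\in(\frac12+\Z)^r$ put $\epsilon(x)=\prod_j(-1)^{x_j-1/2}$. For a polynomial $P_0$ in four variables put
\[
\vartheta(P_0)=\sum_{x\in(\frac12+\Z)^4}\epsilon(x)P_0(x)\,q^{(x,x)/2}.
\]
By Jacobi's identity, $\vartheta(x_1x_2x_3x_4)=\eta^{12}$.

\begin{lemma}\label{quaternion}
Let $l$ be even with $6\le l\le k-4$. Every element of $\eta^{12}M_{l-6}(\OO)$ is $\vartheta(P_0)$ for a harmonic polynomial $P_0$ of degree $l-2$ with coefficients in $\OO$.
\end{lemma}

\begin{proof}
Let $\mathfrak O$ be the Hurwitz order. Let $\xi:\mathfrak O\to\OO$ be a cubic character of $\mathfrak O/(1+i)=\F_4$, extended by zero. Identify $\mathfrak O\otimes\OO$ with the $2\times2$ matrices over $\OO$, and put
\[
X=\{y\in\Sym^{l-2}\OO^2:\ \gamma y=\xi(\gamma)^{-1}y\text{ for all }\gamma\in\mathfrak O^\times\}.
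\]
As $\mathfrak O$ has class number one, $X$ is a space of algebraic modular forms. Its Hecke operators are $T(n)=\frac1{24}\sum_{(x,x)=n}\xi(x)x$ for $n$ odd. By the Jacquet-Langlands correspondence, $X\otimes E$ is isomorphic as a Hecke module to the new subspace of weight $l$ and level $\Gamma_0(4)$. After replacing $\tau$ by $\tau/2$, that subspace consists of the cusp forms on $\SL_2(\Z)$ with the sign character of $\SL_2(\F_2)$. It is thus $\eta^{12}M_{l-6}(E)$.

We claim that $X$ is free of rank one over its Hecke algebra. Let $\mathfrak n$ be a maximal ideal, with residual representation $\overline r$. At $2$, the representation $\overline r$ is induced from a tame cubic character of the unramified quadratic extension. So $\overline r$ is absolutely irreducible, and $H^i(\Q_2,\operatorname{ad}^0\overline r)=0$ for all $i$ because $p>3$. If $\overline r$ became reducible over $\Q(\mu_p)$, it would be isomorphic to its twist by $\omega^{(p-1)/2}$. Its restriction to inertia at $p$ would then force $p\in\{2l-1,2l-3\}$, whereas $p>2l+6$.

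So the Taylor-Wiles method applies, with the Fontaine-Laffaille condition at $p$ and no condition at $2$. Since $p\nmid\#\mathfrak O^\times$, the localized spaces at a Taylor-Wiles level are free over the group ring of diamond operators, with coinvariants $X_{\mathfrak n}$, as in \cite[\S2]{Tay}. By \cite[Theorem 2.1]{Dia}, $X_{\mathfrak n}$ is free over the image of the deformation ring, and the rank is one by multiplicity one. That image is then its own commutant, so it contains every $T(n)$. This proves the claim.

Let $\sum a_nq^{n/2}\in\eta^{12}M_{l-6}(\OO)$. Then $T(n)\mapsto a_n$ is an $\OO$-valued linear form on the Hecke algebra. By the claim there are $y\in X$ and an integral linear form $\mu$ on $\Sym^{l-2}\OO^2$ with $a_n=\mu(T(n)y)$. The polynomial $P(x)=\mu(xy)$ is harmonic and integral, and
\[
\sum a_nq^{n/2}=\frac1{24}\sum_{x\in\mathfrak O}\xi(x)P(x)\,q^{(x,x)/2}.
\]
The three nonzero cosets of $(1+i)\mathfrak O$ contribute equally, because $\xi P$ is invariant under right multiplication by units. Two of them are the sets of half-integral vectors with $\epsilon=1$ and with $\epsilon=-1$, and on these $\xi$ takes the two primitive cube roots of unity as values. So the right side is a unit times $\vartheta(P)$.
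\end{proof}

\begin{theorem}\label{basis}
The map $\Theta:\mathcal M\to J$ is surjective.
\end{theorem}

\begin{proof}
If $P\in\mathcal H$ is odd in $x_8$, then changing the sign of $x_8$ shows that
\[
\Theta(P)=\frac12\sum_{x\in(\frac12+\Z)^8}\epsilon(x)P(x)\,q^{(x,x)/2}e((x_1-x_2)z).
\]
Consider the harmonic polynomials
\[
R_{10}=x_7x_8,\qquad R_{12}=x_7x_8\big(3(x_1+x_2)^2-2x_7^2\big).
\]
The theta series of $x_3x_4x_5x_6R_{10}$ and $x_3x_4x_5x_6R_{12}$ are Jacobi cusp forms of weights $10$ and $12$. They begin with
\[
-\tfrac12\big(e(z)-2+e(-z)\big)q\qquad\text{and}\qquad\tfrac14\big(e(z)+10+e(-z)\big)q .
\]
So they are $-\frac12\phi_{10,1}$ and $\frac14\phi_{12,1}$ in the notation of \cite{EZ}. If $\vartheta(P_0)=\eta^{12}g$, the sum above factors, and
\[
\Theta\big(P_0(x_3,\dots,x_6)R_{10}\big)=-\tfrac12g\,\phi_{10,1},\qquad
\Theta\big(P_0(x_3,\dots,x_6)R_{12}\big)=\tfrac14g\,\phi_{12,1}.
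\]
By Lemma \ref{quaternion} the image of $\Theta$ contains $M_{k-10}(\OO)\phi_{10,1}+M_{k-12}(\OO)\phi_{12,1}$.

This module is all of $J$. Indeed, any $h\in J$ is $g_1\phi_{10,1}+g_2\phi_{12,1}$ with $g_1,g_2$ defined over $E$ \cite[\S3]{EZ}. Setting $z=0$ shows that $12\Delta g_2$ is integral. So $g_2$ is integral, and then so is $g_1$.
\end{proof}

\subsection{An inner product relation}
Let $\Theta^*:\Hom(J,\OO)\to\mathcal M$ be the adjoint of $\Theta$, and let $\mu_\phi=\langle\,\cdot\,,\phi\rangle/\Omega_\phi$. This is a surjective map $J\to\OO$. The next result is an instance of the Rallis inner product formula (compare \cite{Ara}). We derive it directly in order to control the constant.

\begin{proposition}\label{rallis}
We have $\Theta\Theta^*\mu_\phi=C\phi$ with $v(C)=v(\Lalg(k+1,f))-\delta$.
\end{proposition}

\begin{proof}
By \eqref{eichler} and multiplicity one, $\Theta\Theta^*\mu_\phi=C\phi$ for some $C$. By \eqref{shimura} there is a fundamental discriminant $-n$ with $c_\phi(n)\ne0$. Let $c_n$ be the functional $h\mapsto c_h(n)$. By symmetry, $Cc_\phi(n)=\mu_\phi(\Theta\Theta^*c_n)$. We have $\Theta^*c_n=\sum_xZ_x$, where $x$ runs over the vectors of $L^*$ with $2(x,x)=n$. By \cite[\S\S2, 7]{EZ} the number of these vectors is
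\[
r(n)=\frac{L(-2,\chi_{-n})}{\zeta(-5)}=126\,\pi^{-3}n^{5/2}L(3,\chi_{-n}).
\]

Let $\Lambda$ be the even binary lattice of discriminant $-n$ containing a root $\alpha$. It is a maximal lattice. The vectors $x$ correspond to the embeddings $\iota:\Lambda\to E_8$ fixing $\alpha$, with $\iota(\Lambda)=E_8\cap(\Q\alpha+\Q x)$. For $Z\in\Lambda\otimes\C$ put
\[
\theta_\iota=\sum_{y\in E_8}q^{(y,y)/2}e((y,\iota Z)),\qquad\theta_\Lambda=\sum_{y\in\Lambda}q^{(y,y)/2}e((y,Z)).
\]
The components of $\theta_\iota$ are the theta series of the cosets of the complement of $\iota(\Lambda)$, which has rank $6$. The Weyl group of $E_8$ is transitive on roots, so averaging over $\iota$ amounts to averaging over the genus of that complement, with all gluings and with Siegel's weights. The Siegel-Weil formula \cite{Weil}, in the convergent weight $3$, gives
\[
\sum_\iota\theta_\iota=\frac{r(n)}2\sum_{\gamma\in\langle u(1)\rangle\backslash\SL_2(\Z)}\theta_\Lambda|_4\gamma .
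\]

The value $Z_x(y)$ is a polynomial in $(x,y)$ and $(y,y)-(y,\alpha)^2/2$. So $\Theta(Z_x)=\mathcal D\theta_\iota$, where $\mathcal D$ is a differential operator, independent of $\iota$, followed by restriction to $Z=z\alpha$. On the theta components with respect to $\alpha$, it is the development operator of \cite[\S3]{EZ} for weight $7/2$. It therefore intertwines the actions of $\SL_2(\Z)$ in weights $4$ and $k$. The projection of $\Lambda$ to $\alpha^\perp$ is $\Z x$, and $Z_x(tx)=t^\nu Z_x(x)$. Applying $\mathcal D$ gives
\[
\Theta\Theta^*c_n=r(n)Z_x(x)\sum_{t\ge1}t^\nu\,\mathcal P_{nt^2},
\]
where $\mathcal P_d$ is the Jacobi Poincar\'e series of discriminant $-d$. By \cite[II.2]{GKZ},
\[
\langle\mathcal P_d,\phi\rangle=\tfrac12\Gamma(k-\tfrac32)(\pi d)^{3/2-k}c_\phi(d).
\]
The number $\Gamma(k-\frac32)/\sqrt\pi$ is a unit. Using \eqref{zonal}, and then \eqref{shimura} at $s=k+1$, we find
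\[
\langle\Theta\Theta^*c_n,\phi\rangle\sim r(n)\,n^{-5/2}\pi^{2-k}\sum_{t\ge1}\frac{c_\phi(nt^2)}{t^{k+1}}\sim\pi^{-k-1}L(k+1,f)\,c_\phi(n).
\]
Dividing by $\Omega_\phi c_\phi(n)$ gives the result.
\end{proof}

\begin{corollary}\label{e7cong}
Let $t$ be a polynomial over $\OO$ in the $T_\ell$ that kills $\ker\Theta\subset\mathcal M$. Let $t(f)$ be its value at $T_\ell=a_f(\ell)+\ell^{k-3}+\dots+\ell^k$. Then $v(t(f))\ge v(\Lalg(k+1,f))-\delta$.
\end{corollary}

\begin{proof}
By Theorem \ref{basis} there is $P\in\mathcal M$ with $\mu_\phi(\Theta P)=1$. As $t$ is self-adjoint, $tP$ is orthogonal to $\ker\Theta$. By Theorem \ref{basis} again, $tP=\Theta^*\mu$ for some $\mu\in\Hom(J,\OO)$. Hence
\[
t(f)=\mu_\phi(\Theta\Theta^*\mu)=\mu(\Theta\Theta^*\mu_\phi)=C\mu(\phi)\in C\OO.\qedhere
\]
\end{proof}

\begin{lemma}\label{arthur}
The space $\ker\Theta\otimes E$ has a basis of eigenforms. Attached to each is a semisimple $6$-dimensional Galois representation in which $\Frob_\ell$ has trace equal to the eigenvalue of $T_\ell$. It is unramified outside $p$, crystalline with weights in $[0,2k-3]$, and does not contain $\varepsilon^k$.
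\end{lemma}

\begin{proof}
By \cite{Art,Tai} (see also \cite{CR}), each eigenform in $\mathcal M\otimes\C$ has a symplectic parameter $\bigoplus\pi_i[d_i]$ of dimension $6$. The $\pi_i$ are self-dual cuspidal representations of level 1, the infinitesimal character is $\{\pm(k-\frac32),\pm\frac32,\pm\frac12\}$, and each parameter occurs at most once. The eigenvalue of $T_\ell$ is $\ell^{k-3/2}$ times the trace of the Satake parameter. The Galois representation is built from those of the $\pi_i$ \cite[\S8.2]{CL}.

Suppose it contains $\varepsilon^k$. Then $\ell^{3/2}$ is a Satake eigenvalue. By the Jacquet-Shalika bound, the Satake eigenvalues of $\pi_i[d_i]$ have absolute value less than $\ell^{d_i/2}$. So some $d_i\ge4$. The parameter must then be $\pi_g\oplus[4]$ for a newform $g$ of weight $w$ and level 1. By \eqref{eichler} and Theorem \ref{basis}, this parameter occurs in $\mathcal M/\ker\Theta$. By multiplicity one it does not occur in $\ker\Theta$.
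\end{proof}

\section{Selmer groups}

Let $j\in\{k,k+1\}$ and $V_j=\rho_f\otimes\varepsilon^{1-j}$, and let $W_j$ be the quotient of $V_j$ by a stable lattice. We write $\Sel(W_j)=H^1_f(\Q,W_j)$ for the Bloch-Kato Selmer group. This group and that of the Tate dual are finite \cite[Theorem 14.2]{Kat}.

Call a finite $\OO[G_\Q]$-module \emph{admissible} if it is unramified outside $p$ and Fontaine-Laffaille at $p$ with weights in $[1-j,w-j]$. This interval has length at most $p-2$. Admissible modules are closed under sums and subquotients. They include the finite quotients of lattices in crystalline representations unramified outside $p$ with weights in the interval. A class in $H^1(\Q,W_j)$ lies in $\Sel(W_j)$ if and only if, for large $n$, it comes from an admissible extension of $\OO/\varpi^n$ by $W_j[\varpi^n]$. For these facts see \cite[\S2.1]{DFG}.

\begin{lemma}\label{tate}
For $0\le i\le3$, every admissible extension of $\F$ by $\F(-i)$ splits.
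\end{lemma}

\begin{proof}
Such an extension is unramified at $p$ if $i=0$, and split at $p$ if $i>0$. A nonsplit one would therefore give a nonzero $\omega^{-i}$-component in the $p$-class group of $\Q(\mu_p)$. For $i=0$ this is impossible. For $i=1,3$ it is excluded by Herbrand's theorem, since $p\nmid B_2B_4$. For $i=2$ it is excluded by Kurihara's theorem that the $\omega^{p-3}$-component vanishes \cite{Kur}.
\end{proof}

If $\rbar$ is irreducible, all stable lattices are homothetic. Otherwise we have the following.

\begin{lemma}\label{isogeny}
If $\rbar$ is reducible, the length of $\Sel(W_k)$ is independent of the lattice.
\end{lemma}

\begin{proof}
This is the isogeny invariance of the Bloch-Kato conjecture. Adjacent lattices give an exact sequence $0\to\F(n)\to W\to W'\to0$ with $n\in\{1-k,k-2\}$. Form the Selmer complexes with the Fontaine-Laffaille condition at $p$; they fit into an exact triangle. Neither character $\omega^{1-k}$, $\omega^{k-2}$ is $1$ or $\omega$, and the Selmer groups of the Tate duals are finite. So by duality the only cohomology of the complexes of $W$ and $W'$ is the Selmer group in degree one. By Tate's formulas, the Euler characteristic of the complex of $\F(n)$ is the dimension fixed by complex conjugation minus the number of positive weights. This is $1-1$ for $n=k-2$ and $0-0$ for $n=1-k$.
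\end{proof}

\begin{theorem}\label{kato}
Let $j=k$, or let $j=k+1$ and $\rbar$ be irreducible. Then $\length\Sel(W_j)\le v(\Lalg(j,f))$.
\end{theorem}

\begin{proof}
This is Kato's theorem, and we explain how it applies. Let $T$ be the image of $H$ in the quotient attached to $f$, so that $T(w-j)$ is a lattice in $V_j$. Let $\mathbf H^1$ and $\mathbf H^2$ be its Iwasawa cohomology groups over the cyclotomic $\Z_p$-extension. Since $T(w-j)/\varpi$ has no invariants, $\mathbf H^1$ is free of rank one. Let $\mathbf z$ be the zeta element attached to a generator of $T^\pm$, where $\pm=(-1)^{j-1}$. By \cite[Theorem 12.6]{Kat}, the module generated by $\mathbf z$ contains with finite index the module generated by the classes of Kato's integral Euler systems. In particular $\mathbf z\in\mathbf H^1$. We need the inequality
\begin{equation}\label{div}
\length_{\mathfrak p}\mathbf H^2\le\length_{\mathfrak p}\big(\mathbf H^1/\langle\mathbf z\rangle\big)
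\end{equation}
at every height one prime $\mathfrak p$ of the Iwasawa algebra.

For $\mathfrak p\ne(\varpi)$ this is \cite[Theorem 12.5(3)]{Kat}. Let $\mathfrak p=(\varpi)$. If the image of $\rho_f$ contains a conjugate of $\SL_2(\Z_p)$, it is \cite[Theorem 12.5(4)]{Kat}. If $\rbar$ is reducible, the left side vanishes by the Ferrero-Washington theorem and d\'evissage; compare \cite{Wut}. In the remaining case we use \cite[Theorem A]{Xu}. That theorem gives the inequality at $(\varpi)$ for any Euler system with nonzero cyclotomic class, provided the residual representation is absolutely irreducible and has no invariants. We apply it to one of Kato's Euler systems whose class generates $\langle\mathbf z\rangle$ after localizing at $(\varpi)$.

By \cite[\S14.14 and Propositions 14.16, 14.21]{Kat}, the inequalities \eqref{div} imply
\[
\length\Sel(W_j)\le v\big(L(j,f)/(2\pi i)^j\Omega_T\big).
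\]
Here $\Omega_T$ is the period comparing a generator of $T^\pm$ with a generator of $\Fil^{w-1}$ of the filtered module of $T$.

It remains to see that $\Omega_T\sim\Omega^\pm$. Let $T_0\subset H$ be the eigenlattice of $f$. Its $\Fil^{w-1}$ is $\OO f$, so its periods are $\Omega^\pm$. If $\rbar$ is irreducible, $T$ is homothetic to $T_0$. If $\rbar$ is reducible, then $j=k$ and the sign is $-$. By Proposition \ref{eis}(a), passing from $T_0$ to $T$ enlarges the minus part and $\Fil^{w-1}$ by the same index, so the period does not change.
\end{proof}

\section{Residually reducible representations and lattices}

The following proposition replaces the lattice construction of \cite[\S6]{Br11}. It exhibits the order of the Selmer group as an eigenvalue of a Hecke operator. The idea of taking the determinant of a matrix of relations is borrowed from \cite{DKSW}.

\begin{proposition}\label{det}
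Let $j=k$, or let $j=k+1$ and $\rbar$ be irreducible. Let $0\le d\le3$ and
\[
r_0=V_j\oplus1\oplus\varepsilon^{-1}\oplus\dots\oplus\varepsilon^{-d}.
\]
Let $r_1,\dots,r_n$ be representations of $G_\Q$ over $E$ of the same dimension as $r_0$. Suppose they are unramified outside $p$, are crystalline with weights in $[1-j,w-j]$, and have no nonzero invariant vector. Then there is a polynomial $t$ over $\OO$ in variables indexed by the primes $\ell\nmid2p$ with the following property. If $t(r_i)$ is its value at $(\tr r_i(\Frob_\ell))_\ell$, then
\[
t(r_i)=0\quad(i\ge1),\qquad v(t(r_0))=\length\Sel(W_j).
\]
\end{proposition}

\begin{proof}
Suppose the semisimplified reduction of $r_i$ differs from that of $r_0$. Then some Frobenius trace differs modulo $\varpi$, and a linear factor vanishes at $r_i$ and is a unit at $r_0$. So we may assume that all the $r_i$ have the same semisimplified reduction. It is multiplicity free.

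Choose a stable lattice in each $r_i$. For each of the finitely many homothety classes of stable lattices in $V_j$, choose admissible extensions representing all the Selmer classes. Let $R$ be the image of $\OO[G_\Q]$ in the endomorphisms of the direct sum of all these modules. This is a finite $\OO$-algebra, spanned by Frobenius elements. Its simple modules are the constituents of the reduction of $r_0$, and every finite $R$-module is admissible. By construction
\[
\Ext^1_R(\OO,W_j)=\Sel(W_j)
\]
for every choice of lattice, where $G_\Q$ acts trivially on $\OO$.

For each simple module choose a primitive idempotent $e\in R$ such that $Re$ is its projective cover. Each of these idempotents has rank one on every $r_i$. Let $e_0$ be the idempotent of the trivial module, and put $\lat=\ker(Re_0\to\OO)$. For $0\le i\le d$, Lemma \ref{tate} gives
\[
\Hom_R(\lat,\F(-i))=\Ext^1_R(\OO,\F(-i))=0.
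\]
Hence $\lat$ has a finite presentation
\[
\bigoplus_{a}Re_a\longrightarrow\bigoplus_{b}Re_b\longrightarrow\lat\longrightarrow0
\]
in which every $e_b$ belongs to a constituent of the reduction of $V_j$. It is given by a matrix $A=(A_{ab})$ with $A_{ab}\in e_aRe_b$. For any $R$-module $Y$,
\[
\Hom_R(\lat,Y)=\ker\Big(A:\bigoplus_be_bY\to\bigoplus_ae_aY\Big).
\]

First take $Y=W_j$. Since $e_0W_j=0$, this kernel is $\Sel(W_j)$. Write $A$ as a matrix over $\OO$, using bases of the rank one pieces of the lattice. The rows belonging to the characters $\omega^{-i}$ drop out. The length of the kernel is the least valuation of a maximal minor. Let $A'$ be a square submatrix attaining it.

We claim that the rows and columns of $A'$ can be matched so that corresponding idempotents agree. If $\rbar$ is irreducible, only one idempotent occurs. If $\rbar$ is reducible there are two, say $e'$ and $e''$. After a ramified extension of $E$, made at the outset, we can choose the lattice $T=e'T\oplus e''T$ so that both lattices $\varpi^{\pm1}e'T\oplus e''T$ are stable. Passing to these multiplies $\det A'$ by $\varpi^{s}$ and by $\varpi^{-s}$, where $s$ is the difference between the numbers of rows and columns of type $e'$. If $s\neq0$, one of the two lattices would have a smaller Selmer group, contrary to Lemma \ref{isogeny}. This proves the claim.

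Thus $A'$ is an endomorphism of $\bigoplus_be_br_i$ for each $i$. As the $e_b$ have rank one, its determinant is
\[
\sum_\sigma\operatorname{sgn}(\sigma)\prod_{\text{cycles }(b_1\cdots b_h)\text{ of }\sigma}\tr r_i\big(A'_{b_1b_2}A'_{b_2b_3}\cdots A'_{b_hb_1}\big).
\]
Since $R$ is spanned by Frobenius elements, this is $t(r_i)$ for a polynomial $t$ independent of $i$. For $i=0$ its valuation is $\length\Sel(W_j)$. For $i\ge1$ there is a nonzero map $Re_0\to r_i$. It does not factor through $\OO$, because $r_i$ has no invariants. So $\Hom_R(\lat,r_i)\ne0$. Hence $A'$ has a nonzero kernel, and $t(r_i)=0$.
\end{proof}

\section{The size of the Selmer group}

We recall the Galois representations attached to Siegel forms (\cite{Wei}, \cite[\S3]{SU06}). An eigenform in $\mathcal S_k(\Sp_4(\Z))$ has a semisimple $4$-dimensional representation in which the trace of $\Frob_\ell$ is the eigenvalue of the $\ell$th Hecke operator. It is unramified outside $p$ and crystalline with weights in $[0,2k-3]$. For $F_f$ it is $\rho_f\oplus\varepsilon^{k-1}\oplus\varepsilon^{k-2}$. A non-Maass eigenform is not CAP, so its representation is pure of weight $2k-3$ and does not contain $\varepsilon^{k-1}$.

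\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{det} with $j=k$ and $d=1$. For the $r_i$ take the twists by $\varepsilon^{1-k}$ of the representations of a basis of non-Maass eigenforms. We obtain $t\in\T^S$ killing the non-Maass forms, with $v(\lambda_F(t))=\length\Sel(W_k)$. Together with \eqref{cap}, Proposition \ref{siegel} and Theorem \ref{kato}, this gives
\begin{equation}\label{chain}
v(\Lalg(k,f))+\delta\le\length\TNM/I_f\le\length\Sel(W_k)\le v(\Lalg(k,f)).
\end{equation}
This proves the two inequalities, and shows that they are equalities if $\delta\ge0$.

In case (2), $\Lalg(k,f)$ is a unit by Proposition \ref{eis}(b), so all three terms of the theorem vanish. In case (3), $\delta\ge0$ by Proposition \ref{eis}(c).

In case (1), apply Proposition \ref{det} with $j=k+1$ and $d=3$. For the $r_i$ take the twists by $\varepsilon^{-k}$ of the representations in Lemma \ref{arthur}. We obtain a polynomial $t$ in the $T_\ell$ that kills $\ker\Theta$ and satisfies $v(t(f))=\length\Sel(W_{k+1})$. Corollary \ref{e7cong} and Theorem \ref{kato} give
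\begin{equation}\label{chain2}
v(\Lalg(k+1,f))-\delta\le\length\Sel(W_{k+1})\le v(\Lalg(k+1,f)).
\end{equation}
The value $L(k+1,f)$ is nonzero, so $\delta\ge0$.
\end{proof}

\begin{corollary}
In each of the cases (1)--(3) of Theorem \ref{main}, the following are equivalent:
\begin{enumerate}
\item[(i)] $\varpi\mid\Lalg(k,f)$;
\item[(ii)] $\Sel(W_k)\neq0$;
\item[(iii)] the eigenvalues of $F_f$ are congruent modulo $\varpi$ to those of a non-Maass cuspidal eigenform of weight $k$ and level 1.
\end{enumerate}
In case (1) we also have $\Omega_\phi\sim\Omega^+$ and $\length\Sel(W_{k+1})=v(\Lalg(k+1,f))$.
\end{corollary}

\begin{proof}
Condition (iii) says that $I_f$ is a proper ideal, so the equivalence follows from Theorem \ref{main}. In case (1), \eqref{chain} and \eqref{chain2} together give $\delta=0$, and then \eqref{chain2} is an equality.
\end{proof}

\end{document}
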